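# The exact range of gradient regularity for double phase problems, with and without measure data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all exponents $1<p<q$ and $0<\alpha\le1$, in every dimension $n\ge2$, for which solutions of
$$-\operatorname{div}\big(|Du|^{p-2}Du+a(x)|Du|^{q-2}Du\big)=\mu,\qquad 0\le a\in C^{0,\alpha},$$
satisfy a pointwise gradient bound by the Riesz potential of $\mu$. We also determine all exponents for which every scalar local minimizer of the double phase functional is $C^{1,\beta}$. Both answers involve a new threshold, caused by thin tubes in which $a>0$, and all endpoints are decided.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be bounded and open, $n\ge2$. Let $1<p<q$, $0<\alpha\le1$ and $0\le a\in C^{0,\alpha}(\Omega)$. Put
$$H(x,t)=t^p+a(x)t^q,\qquad h(x,t)=H(x,t)/t .$$
We study scalar local minimizers of $\mathcal P(u)=\int H(x,|Du|)\,dx$, and the equation
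$$-\operatorname{div}A(x,Du)=\mu \tag{1.1}$$
with a finite signed measure $\mu$. The field $A(x,\cdot)$ is continuous, is $C^1$ away from $0$, and satisfies
$$\begin{gathered}|A(x,z)|+|\partial_zA(x,z)||z|\le Lh(x,|z|),\qquad \partial_zA(x,z)\zeta\cdot\zeta\ge\nu\frac{h(x,|z|)}{|z|}|\zeta|^2,\\ |A(x,z)-A(y,z)|\le L|a(x)-a(y)||z|^{q-1}+\omega(|x-y|)\big(h(x,|z|)+h(y,|z|)\big).\end{gathered}\tag{1.2}$$
Here $\omega\ge0$ is nondecreasing and $\int_0^1\omega(r)\,dr/r<\infty$. The operator in the abstract is the *model operator*.

### Known results

Colombo and Mingione [CM] and Baroni, Colombo and Mingione [BCM] proved that minimizers of $\mathcal P$ are locally $C^{1,\beta}$ if $q/p\le1+\alpha/n$. By [BCM, Theorems 1.1 and 1.3], this also holds if
$$u\in L^\infty_{\rm loc}\text{ and }q\le p+\alpha,\qquad\text{or}\qquad u\in C^{0,\gamma}_{\rm loc}\text{ and }q<p+\tfrac{\alpha}{1-\gamma}.\tag{1.3}$$
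Hirsch and Schäffner [HS] proved local boundedness if $1/p-1/q\le1/(n-1)$. For $p>n$, Hästö and Ok [HO] obtained $C^{1,\beta}$ regularity under the strict inequality $q<p+\alpha\frac{p-1}{n-1}$. Balci, Diening and Surnachev [BDS] constructed minimizers that are not locally Lipschitz whenever $q>p+\alpha\max\{1,\frac{p-1}{n-1}\}$.

For measure data, Song and Youn [SY] proved Calderón–Zygmund estimates for $2\le p\le n$ under
$$\frac{q-1}{p-1}<1+\frac{\alpha}{n-1},\tag{1.4}$$
and asked about the case of equality. The range $2-1/n<p<2$ is treated in [SYZ]. Baroni [Ba] proved pointwise Riesz potential estimates for $p>2-1/n$, assuming (1.4) if $p\le n$ and $q/p\le1+\alpha/n$ if $p>n$. He also assumes that every positive power of $\omega$ satisfies the Dini condition.

### Solutions

A *weak solution* is a distributional solution $u\in W^{1,1}_{\rm loc}$ with $H(\cdot,|Du|)\in L^1_{\rm loc}$. Let $T_k$ denote truncation at heights $\pm k$.

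We call $u$ an *approximable solution* if there are weak solutions $u_j$ with data $\mu_j\rightharpoonup\mu$ such that $u_j\to u$ and $Du_j\to Du$ locally in measure and, for all balls $B\Subset\Omega$,
$$\limsup_j|\mu_j|(B)\le|\mu|(\overline B),\qquad \sup_j\sup_{k\ge1}\frac1k\int_{B\cap\{|u_j|<k\}}H(x,|Du_j|)\,dx<\infty.\tag{1.5}$$
As in [B+], $Du$ is defined by $DT_ku=1_{\{|u|<k\}}Du$.

We call $u$ a *Dirichlet solution* if in addition $\mu_j\in L^\infty$, $\limsup|\mu_j|(\Omega)\le|\mu|(\Omega)$, and $u_j\in W^{1,H}_0(\Omega)$, the closure of $C_c^\infty(\Omega)$ in the energy space. Testing with $T_k(u_j-t)-T_k(-t)$ then gives
$$\int_{\{|u_j-t|<k\}}H(x,|Du_j|)\,dx\le ck|\mu_j|(\Omega)\qquad(t\in\mathbb R,\ k>0).\tag{1.6}$$
The standard truncation argument of [B+] shows that Dirichlet solutions always exist, and that the SOLA of [SY], [SYZ] and [Ba] are approximable solutions.

### New results

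The relevant conditions are
$$q-p\le\alpha\max\Big\{1,\frac{p-1}{n-1}\Big\},\tag{G}$$
$$(n-1-p)(q-1)<(n-1+\alpha)(p-1),\tag{T}$$
$$(n-1-p)\,q\le(n-1+\alpha)\,p.\tag{T$'$}$$
The last two hold automatically if $p\ge n-1$. Set $\kappa=\alpha/(q-p)$ and
$$\mathbf I^\mu(x,R)=\int_0^R\frac{|\mu|(B_r(x))}{r^{n-1}}\frac{dr}r,\qquad \mathbf N^\mu(x,R)=\sup_{0<r<R}r^\kappa\Big(\frac{|\mu|(B_r(x))}{r^{n-1}}\Big)^{\frac1{p-1}}.$$
In the single case $p<n$, $q=p+\alpha$, we instead let $\mathbf N^\mu$ be the Wolff potential $\int_0^R(r^{1-n}|\mu|(B_r(x)))^{1/(p-1)}dr$. We write $(f)_E$ for the mean of $f$ on $E$.

**Theorem A.** *Assume (G) and (T). Let $u$ be an approximable solution, let $B_R(x)\Subset\Omega$ with $R\le1$, and let $Du$ be approximately continuous at $x$. Put $\Phi=(h(\cdot,|Du|))_{B_R(x)}$. For a Dirichlet solution one may take $\Phi=R^{1-n}|\mu|(\Omega)$ instead. If*
$$[a]_\alpha\big(\mathbf N^\mu(x,R)+R^\kappa\Phi^{1/(p-1)}\big)^{q-p}\le M,\tag{1.7}$$
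*then*
$$h(x,|Du(x)|)\le C\big(\mathbf I^\mu(x,R)+\Phi\big),\qquad C=C(n,p,q,\alpha,\nu,L,\omega,M).\tag{1.8}$$

No smallness of $M$ is required, and the left side of (1.7) is finite whenever the right side of (1.8) is. If (1.4) holds, or holds with equality, then $\kappa(p-1)\ge n-1$. In that case $M$ is controlled by $[a]_\alpha$ and $|\mu|(B_R)+R^{n-1}\Phi$ alone.

**Theorem B.** *If (G) or (T) fails, Theorem A is false for the model operator, with either admissible choice of $\Phi$ when (T) fails. More precisely, if (T) fails, there are coefficients $a_j$ bounded in $C^{0,\alpha}$ and data $f_j\in L^\infty(B_4)$, with $\|f_j\|_{L^1}=1$ and $f_j=0$ in $B_1$, whose solutions with zero boundary values satisfy*
$$\sup_j\int_{B_4}h_j(x,|Du_j|)\,dx<\infty,\qquad \|Du_j\|_{L^\infty(B_{1/2})}\to\infty.$$

The necessity of (G) is the example of [BDS]. The necessity of (T) is new.

Let $\mathbf M_1\mu(x)=\sup_r r^{1-n}|\mu|(B_r(x))$ and $\gamma_0=\frac{n(q-p)}{\alpha(p-1)}$. Condition (1.4) says that $\gamma_0<\frac n{n-1}$.

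**Corollary C.** *Assume (G) and (T), and consider approximable solutions with $h(\cdot,|Du|)\in L^1_{\rm loc}$ that solve (1.1) in distributions.*

1. *If $\mathbf I^\mu(\cdot,R)\to0$ locally uniformly as $R\to0$, for instance if $\mu\in L^{n,1}$, then $Du$ is continuous.*
2. *If $\gamma_0\le\frac n{n-1}$, then $\mathbf M_1\mu\in L^\gamma_{\rm loc}$ implies $h(\cdot,|Du|)\in L^\gamma_{\rm loc}$ for all $1<\gamma<\infty$.*
3. *If $\gamma_0>\frac n{n-1}$, this implication holds for $\gamma_0<\gamma<\infty$, and also for $\gamma=\gamma_0$ if $q<p+\alpha$. It fails for $\frac n{n-1}<\gamma<\gamma_0$.*

This answers the question of Song and Youn: their implication holds at the borderline, and it cannot hold for all $\gamma$ beyond it.

**Theorem D.** *Fix $n,p,q,\alpha$.*

1. *All local minimizers of $\mathcal P$, for all $0\le a\in C^{0,\alpha}$, are locally bounded if and only if (T′) holds.*
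2. *They all have locally Hölder continuous gradient if and only if (G) and (T′) hold.*

For example, let $p=2$, $\alpha=1$ and $n\ge4$. The exact range for minimizers is $q\le\min\{3,2+\frac6{n-3}\}$. The exact range for potential estimates is $q\le3$ and $q<2+\frac3{n-3}$, whereas (1.4) reads $q<2+\frac1{n-1}$.

### Method

We never estimate $A(x,Du)$ in $L^1$ of a ball. We measure it on the best sphere in an annulus, in the spirit of Bella–Schäffner [BS] and [HS]. Lemma 3.1 shows that under (T) the flux has higher integrability on most spheres. This is the only place where (T) is used.

We combine this with a level iteration of Kilpeläinen–Malý type [KiM] and a compactness version of the degenerate/nondegenerate alternative of Kuusi–Mingione [KuM]. An excess based on the flux is also used in [Ba].

## 2. Preliminaries

Sections 2–7 assume (G) and (T). The *data* are $n,p,q,\alpha,\nu,L$, and all constants may depend on them. Put $m=n-1$, $p_0=\min\{p,2\}$, $q_0=\max\{q,2\}$ and $\mathbf h=h(\cdot,|Du|)$. Balls $B_r$ and spheres $S_r$ are centred at $0$ unless stated otherwise. Intervals $I$ are compact, and $I^\Gamma=I+[-\Gamma,\Gamma]$.

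Integrating (1.2) along segments gives, with $s=|z|+|z'|$,
$$\begin{gathered}|A(x,z)-A(x,z')|\le c\frac{h(x,s)}s|z-z'|,\\ (A(x,z)-A(x,z'))\cdot(z-z')\ge\frac{h(x,s)}{cs}|z-z'|^2.\end{gathered}\tag{2.1}$$

**Test functions.** Call $\varphi$ *admissible* if it is bounded, compactly supported and of finite energy. For a weak solution and any constant vector $\zeta$,
$$\Big|\int(A(x,Du)-\zeta)\cdot D\varphi\Big|\le\|\varphi\|_\infty|\mu|(\operatorname{supp}\varphi).\tag{2.2}$$
Indeed, if $p\le n$, the mollifications satisfy $|D\varphi_\varepsilon|\le C/\varepsilon$. Then $q\le p+\alpha$ and Jensen's inequality give $H(\cdot,|D\varphi_\varepsilon|)\le C\,(H(\cdot,|D\varphi|))_\varepsilon$, so $\varphi_\varepsilon\to\varphi$ in energy. If $p>n$, then under (G), [HO, Corollary 1.8] gives smooth approximations converging in energy and in $W^{1,p}$, hence uniformly. We multiply these by a fixed cutoff.

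**The best sphere.** For $0\le f\in L^1(B_r)$ put
$$\langle f\rangle_r=\operatorname*{ess\,inf}_{r/2<s<r}(f)_{S_s}.$$
Given $\varepsilon>0$, choose a compact set $J\subset(r/2,r)$ of positive measure on which $(f)_{S_s}\le\langle f\rangle_r+\varepsilon$. The cutoff
$$\eta_J(x)=|J\cap(|x|,r)|/|J|\tag{2.3}$$
equals $1$ on $B_{r/2}$ and satisfies $\int f|D\eta_J|\le|S_r|(\langle f\rangle_r+\varepsilon)$.

Test with $\eta_J\psi(u)$, where $\psi$ is nondecreasing and $|\psi|=\min\{\operatorname{dist}(\cdot,I),k\}$. With $d_I=\operatorname{dist}(u,I)$, we obtain for all $k>0$
$$\int_{B_{r/2}\cap\{d_I<k\}}H(x,|Dd_I|)\le ck\Big(r^{n-1}\langle\mathbf h1_{\{u\notin I\}}\rangle_r+|\mu|(B_r)\Big).\tag{2.4}$$

**Scaling.** We allow $H=bt^p+a(x)t^q$ with a constant $b>0$, and put $\Lambda=[a]_\alpha/b$. The *$(r,\lambda)$-rescaling* replaces $u$, $A$, $h$ by
$$\frac{u(rx)}{r\lambda},\qquad\frac{A(rx,\lambda z)}{h(0,\lambda)},\qquad\frac{h(rx,\lambda t)}{h(0,\lambda)}.$$
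It preserves (1.2), with modulus $\omega(r\,\cdot)$. It divides $\mathbf h$ and the densities $s^{1-n}|\mu|(B_s)$ by $h(0,\lambda)$, and it replaces $\Lambda$ by
$$\Lambda\,(r^\kappa\lambda)^{q-p}.$$
The rescaled problem is *normalized*, meaning $b+a(0)=1$. A normalized problem with $\Lambda\le M$ has $h(x,t)\approx h(0,t)$ for $x\in B_1$ and $t\le1$, with constants depending on $M$. Normalized solutions are always defined near $\overline{B_1}$.

**Autonomous equations.** Let $\bar g(t)=t$, or $\bar g(t)=bt^{p-1}+(1-b)t^{q-1}$ with $0\le b\le1$. Let $\mathcal B$ satisfy $\mathcal B(0)=0$ and (2.1), with $\bar g$ in place of $h$. If $v$ is a bounded solution of $\operatorname{div}\mathcal B(Dv)=0$ in $B_{1/8}$ and $\int|Dv|\bar g(|Dv|)\le K$, then
$$\|Dv\|_{C^{0,\beta}(B_{1/16})}\le C,\tag{2.5}$$
where $\beta,C$ depend only on the structure constants and $K$.

For fields that are $C^1$ away from $0$ this is Lieberman's estimate [Li, Section 5]. In general, use $\mathcal B_\delta(z)=\int\mathcal B(z+\delta|z|y)\varrho(y)\,dy$, with $\varrho$ a mollifier. For small $\delta$ these fields have uniform structure constants, and $|\mathcal B_\delta(z)-\mathcal B(z)|\le C\delta\bar g(|z|)$. By monotonicity, their solutions with the boundary values of $v$ converge to $v$.

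## 3. Higher integrability on spheres

Let $h=bt^{p-1}+a(x)t^{q-1}$ on $B_1$, with $[a]_\alpha\le Mb$ and $M^{-1}\le b+a\le M$. An *$M$-gauge* is one of the functions
$$g=h,\qquad\text{or}\qquad g(x,t)=t\,\frac{h(x,1+\varepsilon t)}{1+\varepsilon t}\quad(0<\varepsilon\le1).$$
The second type arises on linearizing the equation. Put $G=tg$. Then $G(x,1)\approx1$, $G/t^{p_0}$ is nondecreasing, and $G/t^{q_0}$ is nonincreasing.

A Sobolev function $v$ is *$K$-tame* on a ball $B$ of radius $r$ if
$$|v|\le Kr\ \text{ on at least half of }B,\qquad \int_{B\cap\{|v|<k\}}G(x,|Dv|)\le Kr^{n-1}k\quad\text{for all }k\ge r.$$
This notion is invariant under $v\mapsto v(y+r\,\cdot)/r$.

**Lemma 3.1.** *Let $v$ be $K$-tame on $B_1$ for an $M$-gauge.*

(a) *For $k\ge1$, $\ |\{|v|>k\}|+|\{|Dv|>k\}|\le C(M,K)k^{1-p_0}$.*

(b) *There is $\sigma>0$, depending only on the data, with the following property. If $0<\theta\le1$ and $E\subset B_1$ is measurable, then at least three quarters of the radii $s\in(\theta/2,\theta)$ satisfy*
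$$\int_{S_s\cap E}\big(1+g(x,|Dv|)\big)\le C(M,K,\theta)|E|^\sigma.$$

*Proof.* Put $z=\min\{(|v|-k/2)_+,k/2\}$. For $k\ge2K$, Poincaré's inequality for $z$ gives $k^{p_0}|\{|v|\ge k\}|\le Ck$. Also $k^{p_0}|\{|v|<k,\ |Dv|>k\}|\le Ck$. This proves (a).

For (b), let $\delta>0$ be small. Summing over dyadic levels gives $\int_{B_1}G(x,|Dv|)(1+|v|)^{-1-\delta}\le C$. By Fubini's theorem and (a), for seven eighths of the radii the sphere $S=S_s$ satisfies $v\in W^{1,1}(S)$ and
$$\int_S\frac{G(x,|Dv|)}{(1+|v|)^{1+\delta}}\le C,\qquad |v|\le C\text{ on half of }S.\tag{3.1}$$
We claim that on such a sphere, for large $k$,
$$\int_{S\cap\{|v|>k\}}G(x,k)\le Ck^{1+\delta-\tau},\tag{3.2}$$
where $\tau>0$ does not depend on $\delta$.

*Step 1: selecting discs.* For large $k$ we have $(z)_S\le k/4$, while $z=k/2$ on $\{|v|>k\}$. At a Lebesgue point $x\in S$ of $z$ in this set, sum the Poincaré inequalities on the geodesic discs of radii $2^{-i}\pi s$ centred at $x$. This yields a disc $\Delta$, of some radius $\rho$, with
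$$(|Dz|)_\Delta\ge kN/C,\qquad N=(\rho/\pi)^{\delta-1}\ge1.$$
Let $G^+$ and $G^-$ be $G$ with $a$ replaced by its supremum and its infimum on $5\Delta$. Since $G^-(t)/t$ increases, we have Jensen's inequality in the form $G^-(\frac12(f)_\Delta)\le(G^-(f))_\Delta$. Thus
$$\rho^mG^-(kN)\le C\int_\Delta G(x,|Dz|)\le Ck^{1+\delta}.\tag{3.3}$$
Since $G^-(kN)\ge k^{p_0}/C$, taking $\delta\le(p_0-1)/2$ gives
$$\rho\le Ck^{-\tau_0},\qquad\tau_0=(p_0-1)/(2m).\tag{3.4}$$

*Step 2: the gain from (T).* We show that
$$G^+(k)\le C\rho^{\tau_1}G^-(kN),\tag{3.5}$$
with $\tau_1>0$ independent of $\delta$. First, $G^-(k)\le N^{-1}G^-(kN)\le C\rho^{1/2}G^-(kN)$.

Put $\ell=k$ if $g=h$, and $\ell=\varepsilon k$ otherwise. If $\ell\le1$, then $G^+(k)\le CG^-(k)$, and (3.5) follows. If $\ell>1$, then
$$G(x,kN)\approx(k/\ell)^2\big(b(\ell N)^p+a(x)(\ell N)^q\big).$$
Since $a$ oscillates by at most $Cb\rho^\alpha$ on $5\Delta$,
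$$G^+(k)-G^-(k)\le Cb\rho^\alpha(k/\ell)^2\ell^q\le C\rho^\alpha N^{-p}\ell^{q-p}\,G^-(kN).$$
Moreover, (3.3) gives $\ell^{p-1}\le k\ell^{p-2}\le Ck^\delta\rho^{-m}N^{-p}$, and (3.4) gives $k^\delta\le C\rho^{-\delta/\tau_0}$. Hence
$$\rho^\alpha N^{-p}\ell^{q-p}\le C\rho^{e-c\delta},\qquad e=\alpha+p-(m-p)\frac{q-p}{p-1}.$$
Condition (T) says exactly that $e>0$. For small $\delta$ we get (3.5) with $\tau_1=\min\{1,e\}/2$.

By Vitali's lemma there are disjoint discs $\Delta_i$ of this kind such that the discs $5\Delta_i$ cover almost all of $S\cap\{|v|>k\}$. By (3.3)–(3.5), the left side of (3.2) is at most
$$Ck^{-\tau_0\tau_1}\sum_i\int_{\Delta_i}G(x,|Dz|).$$
This proves (3.2) with $\tau=\tau_0\tau_1$.

*Step 3: the gradient.* Take $\delta\le\tau/2$, and put $w=1+|v|$ and $t=|Dv|$. Summing (3.2) over dyadic $k$ gives $\int_Sg(x,w)w^{\tau/4}\le C$. Choose $\delta$, and then $\sigma'>0$, small enough that the following hold:

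- where $t\le w^{1+2\delta}$, we have $g(x,t)^{1+\sigma'}\le Cg(x,w)w^{\tau/4}$;
- where $t>w^{1+2\delta}$, we have $g(x,t)^{\sigma'}\le Ct^{\sigma'q_0}\le Ctw^{-1-\delta}$.

With (3.1), this gives $\int_Sg(x,|Dv|)^{1+\sigma'}\le C$. Finally, $\mathcal H^m(S_s\cap E)\le C|E|$ for seven eighths of the radii. Hölder's inequality completes the proof. ∎

By (a), tameness passes to subballs of comparable radius, with a larger $K$. Applying (a) to $v_\pm$ shows that the first condition in the definition may be replaced by "$0$ is a median of $v$", again with a larger $K$.

## 4. Raising the level

Let $v$ have finite energy on $B_1$ for an $M$-gauge. Suppose that a vector field $F$ and a measure $\mathfrak m\ge0$ satisfy
$$\begin{gathered}|F|\le M_0(1+g(x,|Dv|)),\qquad F\cdot Dv\ge M_0^{-1}G(x,|Dv|)-M_0,\\ \Big|\int F\cdot D\varphi\Big|\le\|\varphi\|_\infty\mathfrak m(\operatorname{supp}\varphi)\quad\text{for admissible }\varphi.\end{gathered}\tag{4.1}$$
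Write $d_I=\operatorname{dist}(v,I)$ and $E=\{v\notin I\}$. The proof of (2.4) gives
$$\int_{B_{1/2}\cap\{d_I<k\}}G(x,|Dd_I|)\le C(M_0)\big(|E|+k\langle|F|1_E\rangle_1+k\,\mathfrak m(B_1)\big).\tag{4.2}$$

**Lemma 4.1.** *Let $d_I$ be $K$-tame on $B_1$. There are a constant $K_0=K_0(M_0)$ and constants $\Gamma,C$ depending on $M_0,M,K$ such that:*

(a) *If $\mathfrak m(B_r)\le r^{n-1}$ for $r=1,\frac12,\dots,2^{-i}$, then $d_{I'}$ is $K_0$-tame on $B_{2^{-i-1}}$ for every interval $I'\supset I^\Gamma$.*

(b) *If $\mathfrak m(B_1)\le1$ and $J\subset I\subset J^1$, then $d_J$ is $C$-tame on $B_{1/2}$.*

*Proof.* (a) Let $i=0$, and apply Lemma 3.1 to $d_I$. For large $\Gamma$, the set $E=\{v\notin I'\}$ satisfies $|E|\le\frac12|B_{1/2}|$ and $\langle|F|1_E\rangle_1\le1$. Now use (4.2).

For general $i$, repeat this on $B_{1/2},B_{1/4},\dots$ with $K=K_0$. The step on $B_{2^{-l}}$ enlarges the interval by $C2^{-l}$, and these amounts are summable.

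(b) We have $d_J\le d_I+1$ and $\{1<d_J<k\}\subset\{0<d_I<k\}$. So it suffices to bound the energy on $B_{1/2}\cap\{0<d_J<1\}$.

Let $\psi=\pm\min\{d_J,(2-d_J)_+\}$, with the positive sign where $v$ lies above $J$. Test with $\eta^{q_0}\psi$, where $\eta$ is a standard cutoff between $B_{1/2}$ and $B_1$. The terms on $\{1<d_J<2\}$ are bounded because $d_I$ is tame. Therefore
$$\int_{\{0<d_J<1\}}\eta^{q_0}G(x,|Dv|)\le C+C\int_{\{0<d_J<1\}}\eta^{q_0-1}g(x,|Dv|).$$
Absorb the last term using $\eta^{q_0-1}g(x,t)\le\varsigma\eta^{q_0}G(x,t)+g(x,1/\varsigma)$ with $\varsigma$ small. ∎

For weak solutions we take $F=A(x,Du)$ and $g=h$, so that $K_0$ depends only on the data. We say that $u$ is *$(r,\lambda)$-close to $I$* if the $(r,\lambda)$-rescaling of $d_I=\operatorname{dist}(u,I)$ is $K_0$-tame on $B_1$. Explicitly, $d_I\le K_0r\lambda$ on half of $B_r$, and
$$\int_{B_r\cap\{d_I<k\}}H(x,|Dd_I|)\le K_0\,k\,r^{n-1}h(0,\lambda)\qquad(k\ge r\lambda).$$
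This property persists when $\lambda$ increases.

## 5. Regularity when $\Lambda$ is small

For a normalized weak solution put
$$\mathcal E(r,\xi)=\langle|A(\cdot,Du)-A(0,\xi)|\rangle_r.$$

**Lemma 5.1.** *Fix $c_*\in(0,1]$. There are $C\ge1$ and $\beta>0$ such that for each $\theta\in(0,1/16]$ there is $\delta>0$ with the following property. Assume one of the alternatives*

- (D) $\xi=0$ *and* $\varepsilon=1$;
- (N) $c_*\le|\xi|\le1$ *and* $0<\varepsilon\le\delta$.

*If $\mathcal E(1,\xi)\le\varepsilon$ and $|\mu|(B_1)+\Lambda+\omega(1)\le\delta\varepsilon$, then some $\xi'$ satisfies*
$$|\xi'-\xi|\le C\varepsilon,\qquad\mathcal E(\theta,\xi')\le C\theta^\beta\varepsilon.$$
*In case (D) the constants do not depend on $c_*$.*

*Proof.* Take a sequence of problems satisfying the hypotheses, all in the same case, with $\delta_j\to0$. It suffices to prove the conclusion along a subsequence, with $C,\beta$ independent of the sequence and of $\theta$. Put
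$$v_j=\frac{u_j-\xi_j\cdot x-t_j}{\varepsilon_j},\qquad\mathcal A_j(x,z)=\frac{A_j(x,\xi_j+\varepsilon_jz)-A_j(0,\xi_j)}{\varepsilon_j},\qquad F_j=\mathcal A_j(x,Dv_j),$$
where $t_j$ is chosen so that $v_j$ has median $0$ on $B_{1/2}$.

By (2.1) and (2.2), conditions (4.1) hold with uniform constants and $\mathfrak m_j(B_1)\to0$. The gauge $g_j$ is of the first type in case (D). In case (N) it is of the second type, with $\varepsilon=\varepsilon_j$.

Since $(\Lambda_j+\omega_j(1))/\varepsilon_j\to0$, the Arzelà–Ascoli theorem gives $\mathcal A_j(x,z)\to\mathcal B(z)$ locally uniformly along a subsequence. The limit $\mathcal B$ is a field of the kind considered in (2.5), with $\bar g(t)=t$ in case (N).

By (4.2), the $v_j$ are uniformly tame on $B_{1/2}$. We may therefore assume that $v_j\to v$ a.e. there, with $v$ finite, and that the truncations converge weakly in $W^{1,p_0}$.

*Step 1: $v$ is bounded.* Apply Lemma 4.1(a) on $B_{1/4}(y)$, for $y\in B_{1/4}$. For each small dyadic $r$ and all large $j$, we get $|v_j|\le C$ on half of $B_r(y)$. The same then holds for $v$. By Lebesgue's density theorem, $|v|\le C_1-1$ a.e. in $B_{1/4}$, for a uniform constant $C_1$.

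*Step 2: high levels carry no flux.* The sets $B_{1/4}\cap\{|v_j|>C_1\}$ have measure tending to $0$. Lemma 3.1(b) and (4.2), applied on $B_{1/4}$, give
$$\int_{B_{1/8}\cap\{C_1<|v_j|<C_1+1\}}\big(1+G_j(x,|Dv_j|)\big)\to0.$$
Put $\chi_j=\min\{1,(C_1+1-|v_j|)_+\}$. Testing with $\chi_j\varphi$ gives
$$\Big|\int\chi_jF_j\cdot D\varphi\Big|\le o(1)\|\varphi\|_\infty\tag{5.1}$$
uniformly for admissible $\varphi$ supported in $B_{1/8}$. Also, $\chi_jF_j$ is bounded in $L^{q_0'}$, because $g_j^{q_0'}\le C(1+G_j)$.

*Step 3: the gradients converge.* We follow Boccardo and Murat [BM]. Let $\phi$ be a Lipschitz function that equals $v$ on $B_{1/8}$ outside a set of small measure. Use (5.1) with $\varphi=\eta T_\varsigma(v_j-\phi)$, where $0\le\eta\in C_c^\infty(B_{1/8})$. The nonnegative functions
$$\Theta_j=(F_j-\mathcal A_j(x,D\phi))\cdot(Dv_j-D\phi)$$
then satisfy
$$\limsup_j\int_{\{|v_j-\phi|<\varsigma\}}\eta\chi_j\Theta_j\le C_\eta\varsigma-\int\eta\,\mathcal B(D\phi)\cdot DT_\varsigma(v-\phi).$$
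The right side tends to $0$ with $\varsigma$. Hence $\Theta_j\to0$ in measure on $B_{1/8}\cap\{v=\phi\}$, and by (2.1) $Dv_j\to D\phi=Dv$ in measure there. It follows that $Dv_j\to Dv$ in measure on $B_{1/8}$.

*Step 4: conclusion.* By Fatou's lemma and (5.1), $v$ has bounded energy and solves $\operatorname{div}\mathcal B(Dv)=0$ in $B_{1/8}$. Put $z_0=Dv(0)$. By (2.5), after decreasing $\beta$,
$$|z_0|\le C,\qquad|\mathcal B(Dv)-\mathcal B(z_0)|\le C\theta^\beta\quad\text{on }B_\theta.$$
Apply Lemma 3.1(b) to the sets $B_\theta\cap\{|F_j-\mathcal B(Dv)|>\varsigma\}$, for arbitrary $\varsigma>0$. It shows that $\langle|F_j-\mathcal B(Dv)|\rangle_\theta\to0$. So $\xi_j'=\xi_j+\varepsilon_jz_0$ satisfies the conclusion for large $j$. ∎

**Convention.** From now on, $\mathcal D(r)$ is a given majorant on dyadic radii:
$$|\mu|(B_r)\le r^{n-1}\mathcal D(r).\tag{5.2}$$
All iterations below pass from larger balls to smaller ones. A conclusion about $B_\rho$ uses (5.2) only for the finitely many dyadic radii $r\ge\rho$. This will let us pass to approximable solutions.

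**Proposition 5.2.** *Put $\mathcal R(r)=\mathcal D(r)+\Lambda r^\alpha+\omega(r)$. There are $\delta_*,C$, depending only on the data, such that every normalized weak solution with*
$$\langle\mathbf h\rangle_1+\sum_{i\ge0}\mathcal R(2^{-i})\le\delta_*$$
*satisfies $|\{|Du|>C\}\cap B_\rho|\le\frac12|B_\rho|$ for all $\rho\le1/2$.*

*Proof.* Let $C_D,\beta_D$ and $C_N,\beta_N$ be the constants in the two cases of Lemma 5.1. Make the following choices in order.

1. Put $\lambda_*=1/(2C_D)$ and $e_*=\lambda_*^{q-1}\le h(0,\lambda_*)$. Choose $c_*$ with $Lc_*^{p-1}\le e_*/2$.
2. Choose a dyadic $\theta_2\le1/16$ with $C_N\theta_2^{\beta_N}\le1/2$, and let $\delta_2$ be the corresponding $\delta$. Put $\varepsilon_*=\min\{\delta_2,e_*/2,1/(2C_N)\}$.
3. Choose a dyadic $\theta_1\le1/16$ with $C_D\theta_1^{\beta_D}\le\varepsilon_*/4$, and let $\delta_1$ be the corresponding $\delta$.
4. Put $\delta_*=\min\{e_*/L,\ \delta_1e_*,\ \delta_2\varepsilon_*/4\}$.

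Call a dyadic radius $r$ *low* if $\mathcal E(r,0)\le e_*$. The radius $1$ is low.

At a low radius $r$, apply case (D) to the $(r,\lambda_*)$-rescaling. With $r_0=\theta_1r$, we get $\xi_0$ with $|\xi_0|\le1/2$ and $\mathcal E(r_0,\xi_0)\le\varepsilon_*/4$. Put
$$r_i=\theta_2^ir_0,\qquad\varepsilon_0=\frac{\varepsilon_*}4+\frac{\mathcal R(r_0)}{\delta_2},\qquad\varepsilon_{i+1}=\frac{\varepsilon_i}2+\frac{\mathcal R(r_{i+1})}{\delta_2}.$$
Then $\sum\varepsilon_i\le\varepsilon_*$. As long as $|\xi_i|\ge c_*$, case (N) for the $(r_i,1)$-rescaling gives $\xi_{i+1}$ with
$$|\xi_{i+1}-\xi_i|\le C_N\varepsilon_i,\qquad\mathcal E(r_{i+1},\xi_{i+1})\le\varepsilon_{i+1}.$$
Throughout, $|\xi_i|\le\frac12+C_N\varepsilon_*\le1$. If $|\xi_i|<c_*$ at some step, then $r_i$ is low, and we restart from it.

We obtain radii tending to $0$, with consecutive ratios bounded below, at which $\langle\mathbf h\rangle_r\le C$. At these radii, (2.4) and Lemma 3.1(a) give $|\{|Du|>k\}\cap B_{r/2}|\le Ck^{1-p_0}r^n$. Taking $k$ large proves the proposition. ∎

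## 6. Making $\Lambda$ small

The next proposition also covers equality in (G), where scaling alone gives no gain.

**Proposition 6.1.** *Let $u$ be a normalized weak solution with $\Lambda\le M$, $\langle\mathbf h\rangle_1\le1$ and $\mathcal D\le1$. For every $\varepsilon>0$ there are a dyadic $r\in[1/C,1]$ and $\lambda\in[1,C]$, with $C=C(M,\varepsilon)$, such that*
$$\langle\mathbf h\rangle_r\le h(0,\lambda),\qquad r^\kappa\lambda\le\varepsilon.$$

*Proof for $p\le n$.* Here $\kappa\ge1$, so it suffices to make $r\lambda$ small. We use De Giorgi's reduction of oscillation.

Let $P(U,\lambda,r_0)$ be the statement: there is an interval of length $U$ to which $u$ is $(r,\lambda)$-close for all dyadic $r\le r_0$. By (2.4) and Lemma 4.1(a), $P(U_0,1,1/4)$ holds for some $U_0=U_0(M)$.

All rescalings below have $\lambda\ge1$ and $r\lambda\le U_0$. Their parameter $\Lambda$ is at most $MU_0^{q-p}$. Thus the constants in Lemmas 3.1 and 4.1, including $\Gamma\ge1$, depend only on $M$.

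*Claim.* If $U\le U_0$ and $\lambda\ge1$, then $P(U,\lambda,r_0)$ implies $P((1-c_1)U,\lambda',r_0')$. Here $c_1=c_1(M)>0$, while $\lambda'\ge1$ and $r_0'$ depend only on $M,U,\lambda,r_0$.

Put $\vartheta=1/(16\Gamma)$. We shall fix a large integer $N$ and then $\delta\le\vartheta2^{-N}$, both depending only on $M$. Let $r\le r_0$ be the largest dyadic radius with $r\lambda\le\delta U$. By translation and reflection, assume that the interval is $[0,U]$ and that $u\le U/2$ on half of $B_{r/2}$.

Let $t=2^{-i}U$ with $1\le i\le N$. By Lemma 4.1(b),
$$\text{the }(r,t/r)\text{-rescaling of }\operatorname{dist}(u,[0,U-t])\text{ is }C\text{-tame on }B_{1/2}.\tag{6.1}$$
Put $Y(t)=r^{-n}|\{u>U-t\}\cap B_{r/2}|$. Apply the $L^1$ Poincaré inequality and Hölder's inequality to $\min\{(u-U+t)_+,t/2\}$. By (6.1), this gives
$$Y(t/2)\le C\big(Y(t)-Y(t/2)\big)^{1/p_0'}.$$
So $Y(t/2)\le CN^{-1/p_0'}$ for one of these values of $t$, which we fix. Lemma 3.1(a) in the $(r,\lambda)$-rescaling also gives
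$$r^{-n}|\{u<-t/8\}\cap B_r|\le C(2^N\delta)^{p_0-1}.$$

Let $I'=[-t/8,U-t/2]$. Taking $N$ large and then $\delta$ small makes the density of $\{u\notin I'\}$ in $B_{r/2}$ as small as we wish. By (6.1) and Lemma 3.1(b), we can therefore arrange that $u\in I'$ on half of $B_{r/4}$ and
$$\langle\mathbf h1_{\{u\notin I'\}}\rangle_{r/2}\le h(0,\vartheta t/r).$$
Note that $\vartheta t/r\ge\lambda\ge1$. Apply (2.4), and then Lemma 4.1(a) in the $(r/4,\vartheta t/r)$-rescaling. For all dyadic $r'\le r/8$, we find that $u$ is $(r',\vartheta t/r)$-close to every interval containing $(I')^{\Gamma\vartheta t}$. This last interval has length $U-t/4$. The claim follows with $c_1=2^{-N-2}$, $\lambda'=U/r$ and $r_0'=r/8$.

Finitely many applications of the claim make $U$ as small as we wish. Then take the largest dyadic $r\le r_0$ with $r\lambda\le U$. Lemma 4.1(b), with $J$ a point, and Lemma 3.1(b) give $\langle\mathbf h\rangle_{r/2}\le h(0,C(M)U/r)$. This proves the proposition for $p\le n$.

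*Proof for $p>n$.* Now $u$ is continuous, and we may assume $u(0)=0$. By (2.4),
$$\int_{B_{1/2}\cap\{|u|<k\}}H(x,|Du|)\le Ck\qquad(k>0).\tag{6.2}$$
Define $\lambda_r\ge1$ by $h(0,\lambda_r)=r^{1-n}$. By (G), $r^\kappa\lambda_r\le1$. So the $(r,\lambda_r)$-rescaling has $\Lambda\le M$. It also preserves the quotient $k^{-1}\int_{\{|u|<k\}}H$.

Let $0<s<1$, and let $\delta\le s^q$ be small in terms of $s$ and $M$. Consider about $C/\delta$ consecutive disjoint annuli $B_r\setminus B_{r/8}$, with dyadic $r\le\delta$. Fix $k$ smaller than all the corresponding numbers $r\lambda_r$. One of these annuli carries at most $\delta k$ of the integral (6.2).

Rescale with this $r$ and $\lambda_r$. For some $\tau\in(0,1]$ we obtain
$$\int_{(B_1\setminus B_{1/8})\cap\{|u|<\tau\}}H(x,|Du|)\le\delta\tau,\qquad|\mu|(B_1)\le\delta.\tag{6.3}$$
Moreover, (6.2) now holds on $B_1$. Morrey's inequality gives $(\operatorname{osc}_{B_1}T_ku)^p\le C(1+k)$ for all $k$, so $|u|\le C$ in $B_1$.

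We use Moser's logarithmic test. Put $w=u_++s$ and $\chi=\min\{u_+/\tau,1\}$. Let $\eta$ be a cutoff in $B_1\setminus B_{1/8}$ that equals $1$ on $V=B_{3/4}\setminus B_{1/4}$. Testing with $\eta^q\chi/h(0,w)$ and using (6.3) gives
$$\int\eta^q\chi\frac{H(x,|Dw|)}{H(0,w)}\le C\int\eta^{q-1}\chi\frac{h(x,|Dw|)}{h(0,w)}+\frac{C\delta}{h(0,s)}.$$
Since $H(x,w)\approx H(0,w)$, Young's inequality bounds the left side by $C$. The region $\{0<u<\tau\}$ is controlled directly by (6.3). Thus $\int_V|D\log w|^p\le C$, and Morrey's inequality yields $\sup_Vw\le C\inf_Vw$.

Next, $\min_{S_{1/2}}u\le s$. Otherwise $\varphi=\min\{(s-u)_+,s\}1_{B_{1/2}}$ is admissible, with $\varphi(0)=s$ and $\int H(x,|D\varphi|)\le Cs\delta$. For small $\delta$ this contradicts Morrey's inequality.

Hence $u\le Cs$ on $V$, and by symmetry $|u|\le Cs$ on $V$. Testing with $\eta^qu$, for a cutoff $\eta$ supported in $V$, gives
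$$\int_{B_{5/8}\setminus B_{1/2}}H(x,|Du|)\le CH(0,s).$$
Since $h(x,t)\le h(x,s)+H(x,t)/s$, we get $\langle\mathbf h\rangle_1\le h(0,Cs)$ with $C=C(M)$.

Scale back and take $\lambda=\max\{1,Cs\lambda_r\}$. Then $r^\kappa\lambda\le\max\{\delta^\kappa,Cs\}$, which is at most $\varepsilon$ for small $s$. ∎

## 7. Proofs of Theorem A and of the positive parts of Corollary C

### Theorem A

Take $x=0$ and $r_i=2^{-i}R$ for $i\ge1$. We may assume that the right side of (1.8) is finite. For small $\epsilon>0$, replace $\Phi$ by $\Phi+\epsilon$ and put
$$\mathcal D(r)=r^{1-n}|\mu|(\overline{B_r})+\epsilon r,\qquad N=\mathbf N^\mu(0,R)+R^\kappa\Phi^{1/(p-1)}.$$
Then $[a]_\alpha N^{q-p}\le M+1$. Any $(r,CNr^{-\kappa})$-rescaling has $\Lambda\le C^{q-p}(M+1)$.

In Steps 1 and 2, $u$ is any weak solution whose datum satisfies (5.2) and for which $\langle\mathbf h\rangle_{r_1}\le C\Phi$.

*Step 1: a bound at every scale.* We prove that
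$$\langle\mathbf h\rangle_{r_i}\le h(0,CNr_i^{-\kappa})\qquad(i\ge3).\tag{7.1}$$

Suppose $p\ge n$. Then $\kappa(p-1)\ge n-1$. For every $t\in\mathbb R$, (2.4) gives
$$\int_{B_{r_2}\cap\{|u-t|<k\}}H(x,|Du|)\le CkR^{n-1}(NR^{-\kappa})^{p-1}\le Ckr_i^{n-1}h(0,Nr_i^{-\kappa}).$$
Choose $t$ to be a median on $B_{r_i}$, and apply Lemma 3.1(b).

Suppose $p<n$, so that $\kappa\ge1$. Put
$$\lambda_i=\max\{\Phi,\mathcal D(r_1),\dots,\mathcal D(r_i)\}^{1/(p-1)}\le CNr_i^{-\kappa}.$$
By (2.4), the $(r_2,\lambda_2)$-rescaling of $u$ minus a median is tame. This already gives (7.1) for $i=3$. Apply Lemma 4.1(a) one scale at a time. For $i\ge3$, it shows that $u$ is $(r_i,\lambda_i)$-close to an interval of length at most
$$C\sum_{l<i}r_l\lambda_l\le CNr_i^{1-\kappa}.$$
For $\kappa>1$ the last inequality is a geometric sum. For $\kappa=1$ it follows from
$$\sum_lr_l\lambda_l\le R\Phi^{1/(p-1)}+2\sum_lr_l\mathcal D(r_l)^{1/(p-1)}$$
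and the definition of $\mathbf N^\mu$ in that case. Now work in the $(r_i,CNr_i^{-\kappa})$-rescaling. Lemma 4.1(b), with $J$ a point, and Lemma 3.1(b) give (7.1) at $r_{i+1}$.

*Step 2: choosing the scale.* Define $\lambda$ by
$$h(0,\lambda)=\Phi+\sum_{i\ge1}\mathcal D(r_i)\le C\big(\Phi+\mathbf I^\mu(0,R)\big).$$
If $r_3^\kappa\lambda\le N$, take $r=r_1$. Otherwise let $r$ be the first $r_i$ with $r_i^\kappa\lambda\le N$, and use (7.1). In both cases the $(r,C\lambda)$-rescaling satisfies
$$\Lambda\le C,\qquad\langle\mathbf h\rangle_1\le1,\qquad\sum\mathcal D\le1.$$

Let $(r',\lambda')$ be given by Proposition 6.1, and rescale again by $(r',Q\lambda')$ with $Q\ge1$. The quantity in the hypothesis of Proposition 5.2 is then at most
$$2Q^{1-p}+C(Q\varepsilon)^{q-p}+\sum_{i\ge0}\omega(2^{-i}\varepsilon^{1/\kappa}).$$
Choose $Q$ large and then $\varepsilon$ small, so that this is at most $\delta_*$. In the original variables,
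$$|\{|Du|>C\lambda\}\cap B_\rho|\le\tfrac12|B_\rho|\qquad\text{for }\rho\le r/C.\tag{7.2}$$

*Step 3: approximable solutions.* Let $u_j$ approximate $u$. We check that $\langle h(\cdot,|Du_j|)\rangle_{r_1}\le C\Phi$ for large $j$.

For the first choice of $\Phi$, (1.5) shows that the $u_j$ are tame on $B_R$, with some constant independent of $j$. Apply Lemma 3.1(b) to the sets $\{h(\cdot,|Du_j|)>h(\cdot,|Du|)+\epsilon\}$, whose measures tend to $0$. Their contribution is $o(1)$ on three quarters of the spheres. On at least half of the spheres, the mean of $h(\cdot,|Du|)$ is at most $c\Phi$. This gives the bound.

For the second choice of $\Phi$, use (1.6) with $t$ a median. Then apply Lemma 3.1(b) in the $(R,\lambda_0)$-rescaling, where $h(0,\lambda_0)=\Phi$.

For fixed $\rho$, the data $\mu_j$ satisfy (5.2) at all radii $r_i\ge\rho$ once $j$ is large. The numbers $\lambda$ and $r$ do not depend on $j$. By the convention in Section 5, (7.2) holds for $u_j$ at this $\rho$. It passes to $u$ by convergence in measure. Approximate continuity now gives $|Du(0)|\le C\lambda$. Letting $\epsilon\to0$ proves (1.8). ∎

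### Corollary C, part 1

By Theorem A, $u$ is locally Lipschitz, so it is a weak solution. Let $x$ range over a compact set. Normalize at each $x$ with one large value of $\lambda$, so that $|Du|\le1$ nearby and all small radii are low.

Repeat the proof of Proposition 5.2 with $c_*$ arbitrarily small and $\varepsilon_*$ much smaller, in particular with $C_N\varepsilon_*\le c_*$. The sums of $\mathcal R$ over small radii are uniformly small. Hence there is $r_0$, independent of $x$, such that case (D) gives vectors $\xi(r)$ with
$$|\xi(r)|\le\tfrac12,\qquad\mathcal E(r,\xi(r))\le\varepsilon_*/4\qquad\text{for all dyadic }r\le r_0.$$
For $|\xi|\le1$, testing with $\eta_J\cdot(u(y)-u(x)-\xi\cdot(y-x))$ gives
$$(|Du-\xi|^{q_0})_{B_{r/2}(x)}\le C\big(\mathcal E(r,\xi)+\mathcal R(r)\big).$$
So we may assume that $\mathcal E(r,\xi)\le\varepsilon_*$ implies $(|Du-\xi|)_{B_{r/2}(x)}\le c_*$.

Let $x$ be a Lebesgue point of $Du$. If $|\xi(r)|<2c_*$ for all $r\le r_0$, then $|Du(x)|\le3c_*$. Otherwise take the largest $r\le r_0$ with $|\xi(r)|\ge2c_*$. The iteration of case (N) started there never stops, so $|Du(x)-\xi(r)|\le2c_*$. Moreover, either $r=r_0$, or $|\xi(r)|\le|\xi(2r)|+Cc_*\le Cc_*$.

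In every case $|Du(x)-(Du)_{B_{r_0/2}(x)}|\le C(n)c_*$. Thus $Du$ agrees a.e. with a locally uniform limit of continuous functions. ∎

### Corollary C, the implications in parts 2 and 3

If $\gamma_0\le\frac n{n-1}$, then $\mathbf N^\mu(x,R)^{p-1}\le|\mu|(\Omega)$. In part 3, use
$$r^{1-n}|\mu|(B_r(x))\le c(\mathbf M_1\mu)_{B_r(x)}\le Cr^{-n/\gamma}.$$
This shows that $\mathbf N^\mu(\cdot,R)$ is locally bounded in the stated range of $\gamma$.

For fixed small $R$, the constant in (1.8) is therefore locally uniform in $x$. The local Muckenhoupt–Wheeden theorem [AH, Section 3.6] states that $\mathbf M_1\mu\in L^\gamma_{\rm loc}$ implies $\mathbf I^\mu(\cdot,R)\in L^\gamma_{\rm loc}$ for $1<\gamma<\infty$. The implications follow. ∎

## 8. Sufficiency in Theorem D

Assume only (T′). We refine the method of [HS] by a weighted inequality on spheres. For related potential estimates on balls, compare [Ka].

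By scaling, assume $B_1\Subset\Omega$. Constants may depend on $a$. On a sphere $S=S_s$ with $\frac12<s<1$, put
$$I_\beta f(x)=\int_S|x-y|^{\beta-m}f(y)\,d\mathcal H^m(y).$$
Let $v\ge0$ vanish on half of $S$, so that $v\le CI_1|Dv|$ on $S$. Since $a(x)^{1/q}\le a(y)^{1/q}+C|x-y|^{\alpha/q}$,
$$a^{1/q}v\le CI_1(a^{1/q}|Dv|)+CI_{1+\alpha/q}|Dv|.$$

Let $Z=S\cap\{v>0\}$. By Schur's test, $I_1$ has norm at most $C\mathcal H^m(Z)^{1/m}$ on $L^p(Z)$ and on $L^q(Z)$. Condition (T′) is equivalent to
$$\frac1p-\frac1q\le\frac{1+\alpha/q}m.$$
So the Hardy–Littlewood–Sobolev inequality shows that $I_{1+\alpha/q}$ maps $L^p(S)$ to $L^q(S)$, including in the case of equality. With $e=\int_SH(x,|Dv|)$, Hölder's inequality gives
$$\int_Sh(x,|Dv|)\,v\le C\big(\mathcal H^m(Z)^{1/m}e+e^{1+1/p-1/q}\big).\tag{8.1}$$

Let $u$ be a local minimizer, and take $k$ so large that $|\{u>k\}\cap B_1|\le\frac12|B_{1/2}|$. Put
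$$k_i=k+1-2^{-i},\quad r_i=\tfrac12+2^{-i-1},\quad v_i=(u-k_i)_+,\quad E_i=\int_{B_{r_i}}H(x,|Dv_i|).$$
Poincaré's inequality gives
$$|\{u>k_{i+1}\}\cap B_{r_i}|\le C2^{ip}E_i.\tag{8.2}$$
Hence there is a compact set $J\subset(r_{i+1},r_i)$ of positive measure on which $e+\mathcal H^m(Z)\le C^{i+1}E_i$, for $v=v_{i+1}$.

The Euler–Lagrange equation of a minimizer holds for every admissible test function. Test with $\eta_J\min\{v_{i+1},l\}$, let $l\to\infty$, and use (8.1). As long as $C^{i+1}E_i$ is small, we get
$$E_{i+1}\le(C^{i+1}E_i)^{1+\delta},\qquad\delta=\min\Big\{\frac1m,\frac1p-\frac1q\Big\}.$$
Fix a large number $Q$. Since $E_0\to0$ as $k\to\infty$, for large $k$ induction gives $E_i\le Q^{-i}E_0$, and the smallness condition is preserved. By (8.2), $u\le k+1$ in $B_{1/2}$. The same argument applies to $-u$. This proves local boundedness.

Now assume (G) as well. If $p\le n$, the first case of (1.3) applies. If $p>n$, then (T) holds, and Theorem A with $\mu=0$ shows that $u$ is locally Lipschitz. The second case of (1.3) then applies with $\gamma$ close to $1$. ∎

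## 9. Counterexamples

The necessity of (G) in Theorems B and D follows from [BDS]. For the remaining statements, write $x=(y,t)\in\mathbb R^m\times\mathbb R$ and $\zeta(s)=\min\{1,(2-s)_+\}$.

### 9.1. Unbounded minimizers when (T′) fails

Here $m-p>p(p+\alpha)/(q-p)$. Let $\Omega=\{|y|<1\}\times(-1,1)$. Choose distinct points $y_i\to0$, $y_i\neq0$, and radii $\rho_i$ so small that the discs $\{|y-y_i|\le4\rho_i\}$ are disjoint and lie in $\{|y|<1/2\}$. For a large constant $Q$, put
$$a=\sum_i\rho_i^\alpha\zeta\Big(\frac{|y-y_i|}{\rho_i}\Big),\qquad g_i=W_i\,\zeta\Big(\frac{|y-y_i|}{2\rho_i}\Big),\qquad W_i^{q-p}=Q\rho_i^{-p-\alpha}.$$
Then $[a]_\alpha\le1$ and $a|Dg_i|=0$. So $\mathcal P(g_i)=cW_i^p\rho_i^{m-p}$, which is a constant times a positive power of $\rho_i$. If $\rho_i\to0$ fast enough, $g=\sum g_i$ has finite energy.

Let $u$ and $u_i$ minimize $\mathcal P$ in $g+W_0^{1,p}$ and in $g_i+W^{1,p}_0$. By the comparison principle, $u\ge u_i$. On the tube $Z_i=\{|y-y_i|<\rho_i\}\cap\Omega$ we have $a=\rho_i^\alpha$. Hence $\mathcal P(u_i)\le\mathcal P(g_i)$ gives
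$$(|\partial_tu_i|^q)_{Z_i}\le cW_i^p\rho_i^{-p-\alpha}=cW_i^q/Q.$$
Also, $u_i=W_i$ at the ends of the tube. For large $Q$, the mean of $u$ on $Z_i\cap\{|t|<1/2\}$ is therefore at least $W_i/2$. Since $W_i\to\infty$, $u$ is not locally bounded. This completes the proof of Theorem D. ∎

### 9.2. Proof of Theorem B when (T) fails

Here $p<m$ and $(m-p)\frac{q-1}{p-1}\ge m+\alpha$. Let $\Omega=B_4$, and let $d$ be the distance to the segment $\{0\}\times[-3,3]$. For small $\rho$, put
$$W=\rho^{-\frac{m-p}{p-1}},\qquad a=Q\rho^{-m}W^{1-q}\zeta(d/\rho),\qquad f=\frac{1_P}{|P|},\qquad P=\{|y|<\rho,\ 2<t<3\}.$$
The failure of (T) gives $\|a\|_{C^{0,\alpha}}\le2Q$.

Let $u$ minimize $\int(\frac1p|Du|^p+\frac aq|Du|^q-fu)$ in $W^{1,H}_0$. Put $V=(u)_P=\int H(x,|Du|)$. Comparison with $s\,\zeta(d/2\rho)$ gives $-V\le cs^p\rho^{m-p}-s$ for all $s>0$. Hence $V\ge W/c$. Sobolev's inequality in the variable $y$ gives $V\le c\rho^{(p-m)/p}V^{1/p}$. Hence $V\le cW$. It follows that
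$$(|\partial_tu|^q)_{\{|y|<\rho,\,|t|<3\}}\le cW^q/Q.$$
Fix $Q$ large. Then the mean of $u$ on $\{|y|<\rho,\ |t|<1/4\}$ is at least $V/2$, which tends to infinity as $\rho\to0$.

On the other hand, $\int|DT_ku|^p\le k$. The standard consequences of this bound [B+] are $|\{|u|>k\}|\le ck^{1-p}$ and $\int|Du|^{p-1}\le c$. The first shows that $u$ stays bounded on half of $B_{1/2}$, so $\|Du\|_{L^\infty(B_{1/2})}\to\infty$. Finally,
$$\int a|Du|^{q-1}\le V^{1/q'}\Big(\int a\Big)^{1/q}\le cQ^{1/q}.$$
Thus $\int h(x,|Du|)$ stays bounded. This contradicts (1.8) for $x\in B_{1/2}$ and $R=1/2$, with either choice of $\Phi$. ∎

### 9.3. Failure of the Calderón–Zygmund implication

Let $\frac n{n-1}<\gamma<\gamma_0$. Fix a nonzero function $0\le\chi\in C_c^\infty(1,2)$. Let $d$ be the distance to the disc $\{|y|\le1,\ t=0\}$, and put
$$U(x)=\int_{d(x)}^\infty\chi(s)^{1/(p-1)}ds.$$
Then $U$ is supported in $B_3$, and $|DU|^{p-2}DU=-\chi(d)Dd$ is Lipschitz. For $|y|<1$, $U$ depends only on $t$.

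For $N\ge2$ and $r\le1$, put $\rho=r/N$ and define
$$u=r\lambda U(x/r),\qquad a=\big(\rho-\operatorname{dist}(x,\{0\}\times[-2r,2r])\big)_+^\alpha,\qquad\lambda^{q-p}\rho^\alpha=N^{m}.$$
Where $a|Du|\ne0$, the coefficient depends only on $y$, and $u$ only on $t$. So $u$ solves the model equation with a bounded datum $\mu$ satisfying
$$|\mu(rx)|\le c\lambda^{p-1}r^{-1}\nu_N(x),\qquad\nu_N=1_{B_3}+N^m1_{\{|y|<1/N,\ |t|<2\}}.$$
We have $\mathbf M_1\nu_N\le c(|y|+1/N)^{2-n}$ in $B_6$, and $\mathbf M_1\nu_N\le c|x|^{1-n}$ outside $B_6$. Since $\gamma>\frac n{n-1}$, this gives $\|\mathbf M_1\nu_N\|_{L^\gamma(\mathbb R^n)}=o(N^{m/\gamma'})$ as $N\to\infty$.

With $X=\lambda^{p-1}r^{n/\gamma}$, we obtain
$$\|\mathbf h\|_{L^\gamma}\ge c^{-1}XN^{m/\gamma'},\qquad\|\mathbf M_1\mu\|_{L^\gamma}\le X\,o(N^{m/\gamma'}),\qquad\|\mu\|_{L^1}+\|\mathbf h\|_{L^1}\le cX.$$
For fixed $N$ we have $X=c(N)r^{n/\gamma-n/\gamma_0}$, with $c(N)\ge1$. Since $\gamma<\gamma_0$, we can choose $r=r(N)$ so that $XN^{m/\gamma'}=1$. Then $r(N)\to0$ as $N\to\infty$.

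Let $N_i\to\infty$ rapidly, and add disjoint translates of these functions and of their coefficients, inside a compact subset of $\Omega$. The resulting coefficient has $[a]_\alpha\le1$. The sum is a distributional solution with integrable flux, and it is a Dirichlet solution, approximated by the partial sums. Its datum satisfies $\mathbf M_1\mu\in L^\gamma$, but $\mathbf h\notin L^\gamma_{\rm loc}$. This completes the proof of Corollary C. ∎

## References

[AH] D. R. Adams, L. I. Hedberg, *Function Spaces and Potential Theory*, Springer, 1996.

[B+] P. Bénilan, L. Boccardo, T. Gallouët, R. Gariepy, M. Pierre, J. L. Vázquez, An $L^1$-theory of existence and uniqueness of solutions of nonlinear elliptic equations, *Ann. Scuola Norm. Sup. Pisa* 22 (1995).

[Ba] P. Baroni, Potential theory for double phase equations with measure data, arXiv:2611.22684.

[BCM] P. Baroni, M. Colombo, G. Mingione, Regularity for general functionals with double phase, *Calc. Var. PDE* 57 (2018), 62.

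[BDS] A. Kh. Balci, L. Diening, M. Surnachev, New examples on Lavrentiev gap using fractals, *Calc. Var. PDE* 59 (2020), 180; and Scalar minimizers with maximal singular sets and lack of Meyers property, arXiv:2312.15772.

[BM] L. Boccardo, F. Murat, Almost everywhere convergence of the gradients of solutions to elliptic and parabolic equations, *Nonlinear Anal.* 19 (1992).

[BS] P. Bella, M. Schäffner, Local boundedness and Harnack inequality for solutions of linear nonuniformly elliptic equations, *Comm. Pure Appl. Math.* 74 (2021).

[CM] M. Colombo, G. Mingione, Regularity for double phase variational problems, *Arch. Ration. Mech. Anal.* 215 (2015); and Bounded minimisers of double phase variational integrals, ibid. 218 (2015).

[HO] P. Hästö, J. Ok, Optimal approximation results for non-standard growth functionals in the super-dimensional case, arXiv:2611.15428.

[HS] J. Hirsch, M. Schäffner, Growth conditions and regularity, an optimal local boundedness result, arXiv:1911.12822.

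[Ka] Y. Kaiho, On very weak solutions of certain elliptic systems with double phase growth, arXiv:2602.03044.

[KiM] T. Kilpeläinen, J. Malý, The Wiener test and potential estimates for quasilinear elliptic equations, *Acta Math.* 172 (1994).

[KuM] T. Kuusi, G. Mingione, Linear potentials in nonlinear potential theory, *Arch. Ration. Mech. Anal.* 207 (2013).

[Li] G. M. Lieberman, The natural generalization of the natural conditions of Ladyzhenskaya and Ural'tseva for elliptic equations, *Comm. PDE* 16 (1991).

[SY] K. Song, Y. Youn, Gradient estimates for degenerate elliptic measure data problems with double phase, arXiv:2605.02470.

[SYZ] K. Song, Y. Youn, A. Zatorska-Goldstein, Gradient estimates for singular elliptic measure data problems with double phase, arXiv:2605.18235.
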